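\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Unbounded rough solutions of periodic NLS]{Almost Conservation Laws\\ and Unbounded Rough Solutions\\ to a Periodic Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use almost conservation laws to show that the cubic defocusing Schr\"odinger equation on $\T^2$ has global solutions with unbounded $H^s$ norm, for every $0<s<\frac16$. The initial data with this property form a residual subset of $H^s(\T^2)$.
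\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

We consider the defocusing cubic Schr\"odinger equation on the square torus $\T^2=(\R/2\pi\Z)^2$,
\begin{align}
i\partial_t\phi+\Delta\phi&=|\phi|^2\phi, \label{nls}\\
\phi(0)&=\phi_0\in H^s(\T^2). \label{data}
\end{align}
Our concern is the size, at large times, of solutions whose energy is infinite.

The problem is locally well-posed when $s>0$ \cite{B93}. Its solutions conserve the mass $\int|\phi|^2$, and those in $H^1$ conserve the energy
\begin{equation}\label{energy}
E(\phi)=\int_{\T^2}\tfrac12|\nabla\phi|^2+\tfrac14|\phi|^4\,dx .
\end{equation}
A solution in $H^1$ is therefore bounded in $H^s$ for all $0\le s\le1$. For data outside $H^1$ these laws give no control of any norm stronger than $L^2$.

Two methods were devised to fill this gap. Bourgain \cite{B98} evolved the high and low frequencies separately. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT02} showed instead that the energy of a smoothed solution changes slowly. They obtained global solutions in $H^s(\R^2)$ for $s>\frac47$ and in $H^s(\R^3)$ for $s>\frac56$, with upper bounds that permit polynomial growth of the norm. In Euclidean space no such growth takes place: solutions scatter for all $s\ge0$ in the plane \cite{D}, and for all $s>\frac12$ in three dimensions \cite{SZ}. On $\T^2$ the method of \cite{CKSTT02} gives global solutions for $s>\frac23$ \cite{DPST}, and Herr and Kwak \cite{HK} have proved global well-posedness for all $s>0$. This leaves the question whether the periodic solutions stay bounded.

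That question is the low regularity form of a problem of Bourgain \cite{B00}, who asked, for $s>1$, whether some solution has unbounded $H^s$ norm. The authors of \cite{CKSTT02} constructed in \cite{CKSTT10} small solutions whose norm grows by any prescribed finite factor, and Guardia and Kaloshin \cite{GK} made the construction quantitative. For $0<s<1$, finite growth from nearby data was obtained at plane waves by Hani \cite{H}, and at a family of small finite gap solutions by Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP}. Unbounded orbits are known for related models, among them the cubic equation on $\R\times\T^2$ \cite{HPTV}, modifications of \eqref{nls} \cite{H}, and the Szeg\H o equation \cite{GG}. To our knowledge none has been found for \eqref{nls} itself, in any Sobolev space. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $0<s<\frac16$. For a residual set of data $\phi_0\in H^s(\T^2)$, the solution of \eqref{nls}--\eqref{data} satisfies
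\begin{equation}\label{growth}
\limsup_{t\to+\infty}\frac{\|\phi(t)\|_{H^s}}{(\log t)^c}
=\limsup_{t\to-\infty}\frac{\|\phi(t)\|_{H^s}}{(\log|t|)^c}=\infty .
\end{equation}
\end{theorem}

Here the solution is the global one given by \cite{HK}. From that paper we use only that $\phi_0\mapsto\phi(t)$ is continuous on $H^s(\T^2)$ for each $t$ and extends the flow on smooth data. A set is residual if it contains a countable intersection of open dense sets. Thus every ball in $H^s$ contains data with unbounded orbits, as well as smooth data with bounded ones. In particular, no conserved quantity which is finite on $H^s(\T^2)$ can control the $H^s$ norm. Solutions depending on two variables give unbounded orbits on $\T^d$ for every $d\ge2$.

Theorem \ref{main} does not settle Bourgain's problem for $s>1$, and it leaves open the range $\frac16\le s<1$. The exponent $\frac16$ comes from the proof, and we have no reason to think it is a true threshold.

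Hani \cite{H} observed that Baire's theorem yields unbounded orbits if large finite growth can be produced near a dense set of data. The obstacle is that one does not know how a general smooth datum $U_0$ evolves. We add to $U_0$ a copy of the cascade of \cite{CKSTT10}, run backwards as in \cite{GHHMP}, at frequency $N$ and amplitude $\eps\approx N^{-s}$. The cascade needs a time $T\approx\eps^{-2}$. During this time errors in the low frequencies may be amplified by a factor $e^{CT}$. Moreover a mode of the cascade and a low mode can resonantly excite two new modes at the rate $\eps$, which is much faster than the cascade.

We therefore make no attempt to follow the low frequencies. We place the cascade in a sparse lattice near which the fast resonances are absent or weak. We then show that three quantities vary slowly: the energy of the low frequencies, the distance from the high frequencies to the cascade, and a mass weighted exponentially in the distance to the lattice. The last of these keeps the solution so small away from the lattice that the factor $e^{CT}$ does no harm. Almost conservation laws with exponential weights were used by Selberg and Tesfahun \cite{ST} to bound radii of analyticity.

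Section \ref{s:notation} contains notation and the estimates we need. In Section \ref{s:main} we state the almost conservation laws and deduce Theorem \ref{main}. They are proved in Section \ref{s:proof}, and the cascade is constructed in Section \ref{s:set}.

\section{Estimates, Norms, and Notation}\label{s:notation}

Throughout, $N$ is a large integer, and $o(1)$ refers to $N\to\infty$. We use a small parameter $\beta>0$, which will depend only on $s$. The notation $A\lesssim B$ allows a constant independent of $N$. The notation $A\la B$ means that $A\le N^{C\beta}B$ for all large $N$, with $C$ an absolute constant. We put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\D=i\partial_t+\Delta$. We identify $\Z^2$ with $\Z[i]$. Juxtaposition of two vectors is their complex product, and a dot is their Euclidean inner product.

The torus has measure one. We write $\|f\|$ for the $L^2$ norm, $\langle f,g\rangle=\int f\bar g$, and $\|f\|_A=\sum_\xi|\hat f(\xi)|$. Then
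\[
\|fg\|\le\|f\|_A\|g\|,\qquad \|fg\|_A\le\|f\|_A\|g\|_A,
\]
and these bounds persist if a bounded multiplier is inserted in the product. If $f$ has frequencies of size at most $N^2$, then $\|f\|_A\lesssim(\log N)^{1/2}\|f\|_{H^1}$.

A \emph{quadruple} consists of four frequencies with $\xi_1-\xi_2+\xi_3=\xi_4$. Its resonance function is
\begin{equation}\label{Omega}
\Omega=|\xi_1|^2-|\xi_2|^2+|\xi_3|^2-|\xi_4|^2=-2(\xi_1-\xi_2)\cdot(\xi_3-\xi_2).
\end{equation}
If $a_j=\hat f_j(t,\xi_j)$ and $a_j'=\widehat{\D f_j}(t,\xi_j)$, then
\begin{equation}\label{product}
\D\big(a_1\bar a_2a_3e^{i\xi_4\cdot x}\big)
=\big(\Omega a_1\bar a_2a_3+a_1'\bar a_2a_3-a_1\bar a_2'a_3+a_1\bar a_2a_3'\big)e^{i\xi_4\cdot x}.
\end{equation}
Likewise $i\partial_t(a_1\bar a_2a_3\bar a_4)$ equals $\Omega a_1\bar a_2a_3\bar a_4$ plus four terms in which one $a_j$ is replaced by $\pm a_j'$.

Let $\|f\|_{X^b}=\|\langle\tau+|\xi|^2\rangle^b\tilde f(\tau,\xi)\|_{L^2_\tau\ell^2_\xi}$, where $\tilde f$ is the space-time Fourier transform. Let $X^b(I)$ be the restriction of this space to an interval $I$. We abbreviate
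\[
X(I)=X^{\frac12+\beta}(I),\qquad
\|f\|_{X_A(I)}=\sum_\xi\|\hat f(\xi)e^{i\xi\cdot x}\|_{X(I)}.
\]
For $|I|\le1$ and $t_0\in I$ we have the standard estimate (see \cite[\S2.6]{T})
\begin{equation}\label{duhamel}
\|f\|_{X(I)}\lesssim\|f(t_0)\|+\|\D f\|_{X^{-\frac12+\beta}(I)},
\end{equation}
and the last term is at most $\|\D f\|_{L^2(I\times\T^2)}$.

\begin{lemma}\label{multi}
Let $|I|\le1$, and let $f_1,\dots,f_4$ have frequencies of size at most $N^2$. For a function $\mu$ on quadruples of such frequencies put
\[
Q_\mu=\int_I\sum\mu\,\hat f_1(\xi_1)\overline{\hat f_2(\xi_2)}\hat f_3(\xi_3)\overline{\hat f_4(\xi_4)}\,dt .
\]
\begin{enumerate}
\item[(a)] If $|\mu|\le1$, then $|Q_\mu|\la\prod_{j=1}^4\|f_j\|_{X(I)}$, and
\[
\Big\|\sum\mu\,\hat f_1(\xi_1)\overline{\hat f_2(\xi_2)}\hat f_3(\xi_3)e^{i\xi_4\cdot x}\Big\|_{X^{-\frac12+\beta}(I)}\la\prod_{j=1}^3\|f_j\|_{X(I)}.
\]
\item[(b)] If $|\mu|\le\langle\Omega\rangle^{1/2}$, then $|Q_\mu|\la\|f_l\|_{X_A(I)}\prod_{j\ne l}\|f_j\|_{X(I)}$ for each $l$.
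\end{enumerate}
\end{lemma}

\begin{proof}
For such frequencies, Bourgain's estimate \cite{B93} gives $\|f\|_{L^4(\R\times\T^2)}\la\|f\|_{X^{1/2+\beta}}$. The Sobolev and Bernstein inequalities give $\|f\|_{L^4}\lesssim N\|f\|_{X^{1/4}}$. By interpolation, $\|f\|_{L^4}\la\|f\|_{X^{1/2-\beta}}$.

Extend the $f_j$ to all times and absorb the indicator of $I$ into $f_4$, which remains controlled in $X^{1/2-\beta}$. Replacing space-time Fourier transforms by their moduli does not change the norms. Part (a) now follows from H\"older's inequality and duality.

In (b) we may take $l=1$. Since $|\Omega|\lesssim N^4$, we have
\[
\langle\Omega\rangle^{1/2}\la\sum_{j=1}^4\langle\tau_j+|\xi_j|^2\rangle^{\frac12-\beta}
\]
when $\tau_1-\tau_2+\tau_3=\tau_4$. If the weight falls on $f_j$ with $j\ne1$, put that factor in $L^2_{t,x}$, put $f_1$ in $L^\infty_{t,x}$, and put the other two in $L^4$. If it falls on $f_1$, put that factor in $L^2_tL^\infty_x$, put $f_2$ in $L^\infty_tL^2_x$, and put $f_3,f_4$ in $L^4$.
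\end{proof}

We will also use the quantitative form, due to Guardia and Kaloshin \cite[Theorem 3]{GK}, of the main dynamical result of \cite{CKSTT10}. We have conjugated their system and reversed the order of its indices.

\begin{theorem}\label{toy}
There are absolute constants $\nu,C>0$ such that, for all large $n$, the system
\begin{equation}\label{toyeq}
i\dot b_j=-|b_j|^2b_j+2\bar b_j(b_{j-1}^2+b_{j+1}^2),\qquad 0\le j\le n,\quad b_{-1}=b_{n+1}=0,
\end{equation}
has a solution with $\sum_j|b_j|^2\le2$ and a time $0<\tau_0\le Cn^2$ for which
\[
|b_j(0)|\le e^{-\nu n}\quad(j\ne n-2),\qquad |b_1(\tau_0)|\ge\tfrac12 .
\]
\end{theorem}

Since $\dot b_1$ is bounded, we also have $\tau_0\gtrsim1$.

\section{Almost conservation and Proof of Theorem \ref{main}}\label{s:main}

Fix $0<s<\frac16$ and a trigonometric polynomial $U_0$. We will perturb $U_0$ by a solution of the resonant system
\begin{equation}\label{resonant}
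i\dot r_\lambda=-|r_\lambda|^2r_\lambda+\sum r_{\lambda_1}\bar r_{\lambda_2}r_{\lambda_3},\qquad\lambda\in\Lambda .
\end{equation}
Here $\Lambda\subset\Z^2$ is finite. The sum is over those $\lambda_1,\lambda_2,\lambda_3\in\Lambda$ for which $\lambda_1,\lambda_2,\lambda_3,\lambda$ are consecutive vertices of a nondegenerate rectangle. Write $|r|_s^2=\sum_\lambda|\lambda|^{2s}|r_\lambda|^2$. The following is proved in Section \ref{s:set}.

\begin{proposition}\label{set}
There is an absolute constant $c_0>0$ such that for all large $n$ there are a lattice $\Gamma\subset\Z^2$ and a set $\Lambda\subset\Gamma\cap\{|\lambda|\le C(s)^n\}$ with the following properties.
\begin{enumerate}
\item[(i)] If three vertices of a nondegenerate rectangle lie in $\Lambda$, so does the fourth.
\item[(ii)] If $\lambda,\lambda',\lambda''\in\Lambda$, then $\lambda\cdot\lambda'\ne0$, $\lambda+\lambda'\ne0$ and $\lambda-\lambda'+\lambda''\ne0$.
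\item[(iii)] No element of $\Lambda$ is the sum of two orthogonal nonzero elements of $\Gamma$.
\item[(iv)] The system \eqref{resonant} has a solution on $[0,\tau_0]$, where $1\lesssim\tau_0\lesssim n^2$, with
\[
\sum_\lambda|r_\lambda(\tau)|\le n2^n,\qquad |r(\tau_0)|_s\ge\tfrac12,\qquad |r(\tau_0)|_s\ge e^{c_0n}|r(0)|_s .
\]
\end{enumerate}
\end{proposition}

We apply this with
\[
n=\lfloor\tfrac12\log\log N\rfloor,\qquad\text{and we put}\qquad\sigma=N^{-s-\frac16}.
\]
The cardinality of $\Lambda$ and the sizes of its elements are then $N^{o(1)}$. We move $\Lambda$ to frequency $N$ by multiplying it by a Gaussian integer $Z$.

\begin{lemma}\label{choiceZ}
For large $N$ there is $Z\in\Z^2\cap[N,2N]^2$ such that
\begin{align}
|(Z\lambda)\cdot b|&\ge N^{1-\beta}/|b|,\label{D1}\\
\langle(Z\lambda-p-b)\cdot b\rangle\,\langle p\rangle^2&\ge\sigma^{-1}\label{D2}
\end{align}
for all $\lambda\in\Lambda$ and all $p,b\in\Z^2$ with $0<|b|\le2\sigma^{-2}$.
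\end{lemma}

\begin{proof}
Choose $Z$ uniformly at random. Let $e(g)$ denote the greatest common divisor of the coordinates of $g$. We have $(Z\lambda)\cdot b=Z\cdot g$ with $g=\bar\lambda b$. Here $|b|\le|g|\le N$, and $e(g)\le|\lambda|^2e(b)$ because $\lambda g=|\lambda|^2b$. The values of $Z\cdot g$ are multiples of $e(g)$, and each is taken by $O(Ne(g)/|g|)$ points $Z$. So $(Z\lambda)\cdot b$ lies in a given interval of length $2H$ with probability at most
\[
N^{-1+o(1)}\,\frac{H+e(b)}{|b|}.
\]
Note also that $\sum_{0<|b|\le R}e(b)/|b|\lesssim R\log R$.

Taking $H=N^{1-\beta}/|b|$ and summing, we find that \eqref{D1} fails for some $\lambda,b$ with probability at most $N^{o(1)}(N^{-\beta}+\sigma^{-2}N^{-1})$. Condition \eqref{D2} can fail only when $|p|\le\sigma^{-1/2}$. Taking $H=\sigma^{-1}\langle p\rangle^{-2}$ and summing, we find that it fails with probability at most $N^{-1+o(1)}\sigma^{-3}$. Both probabilities tend to zero, since $s<\frac16$.
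\end{proof}

Define $\eps$ and $T$ by
\[
\eps|Z|^s|r(\tau_0)|_s=e^{c_0n/2},\qquad T=\tau_0\eps^{-2}.
\]
Then $\eps=N^{-s+o(1)}$ and $T=N^{2s+o(1)}$. Hence there is $\delta=\delta(s)>0$ such that, for large $N$,
\begin{equation}\label{small}
\sigma^{1/2}\le\eps,\qquad
\sigma T\le\eps\sigma^{1/2}T\le N^{-\delta},\qquad
\sigma^{-3}N^{-1}\le N^{-\delta}.
\end{equation}
We take $\beta$ so small that each of the finitely many losses $N^{C\beta}$ below is negligible compared with $N^\delta$.

The cascade is the function
\begin{equation}\label{V}
V(t,x)=\eps e^{-2iMt}\sum_{\lambda\in\Lambda}r_\lambda(\eps^2t)\,e^{i((Z\lambda)\cdot x-|Z\lambda|^2t)},
\end{equation}
where $M=\|U_0+V(0)\|^2\lesssim1$. By Proposition \ref{set}(iv),
\begin{gather}
\|V(0)\|_{H^s}\lesssim(\log N)^{-c_0/4},\qquad
\|V(T)\|_{H^s}\gtrsim(\log N)^{c_0/4},\label{Vgrows}\\
\|V\|_A+\|\D V\|_A\la\eps,\qquad
\int_0^T\|V\|_A^2\,dt\lesssim n^44^n=o(\log N).\label{Vbounds}
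\end{gather}

Next we measure distance to the lattice $Z\Gamma$ by
\[
\omega(\xi)=\min\{\sigma|k|+\sigma^{1/2}|m|:\ \xi=Zm+k,\ m\in\Gamma,\ k\in\Z^2\}.
\]
This function is even and subadditive, and $\omega(\xi)\le\sigma|\xi|$. Let $\B=\{\omega\le\sigma^{-1}\}$. Since $\sigma^{-2}\le N^{2/3}$, each $\xi\in\B$ has a unique representation $\xi=Zm+k$ with $|k|\le\sigma^{-2}$, and $|\xi|\le N^2$. We call $m$ the \emph{index} of $\xi$. For a quadruple in $\B$ the indices satisfy $m_1-m_2+m_3=m_4$.

Let $\Pi$ be the Fourier projection to $\B$, and let $\Pi_0$ be the projection to the frequencies in $\B$ of index zero. Let $u$ solve
\begin{equation}\label{galerkin}
\D u=\Pi(|u|^2u),\qquad u(0)=U_0+V(0).
\end{equation}
This is an ordinary differential equation which conserves $\|u\|^2=M$, so $u$ is global. Define
\[
U=\Pi_0u,\qquad y=u-U-V,\qquad
\hat h(\xi)=e^{\omega(\xi)}1_{\{\omega(\xi)\ge1/3\}}\,\hat u(\xi).
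\]
At time zero $U=U_0$ and $y=h=0$. Our main estimate is the following.

\begin{proposition}\label{almost}
For large $N$ and all $0\le t\le T$,
\begin{align}
E(U(t))&=E(U_0)+o(1),\label{lawE}\\
\|y(t)\|&\le\eta,\qquad\text{where }\eta=\sigma^{-1/2}N^{-1},\label{lawy}\\
\|h(t)\|&\le N^\beta\sigma.\label{lawh}
\end{align}
Moreover $\|u(t)\|_A\la1$.
\end{proposition}

\noindent{\bf Remark.} The proposition does not say that $U$ stays close to the solution with data $U_0$. Only its energy and its decay in frequency are controlled.
\medskip

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi$ be the smooth solution of \eqref{nls} with data $U_0+V(0)$. Each term of $(1-\Pi)(|u|^2u)$ has a factor at a frequency with $\omega>1/(3\sigma)$. Since $\B$ has $O(N^4)$ elements, Proposition \ref{almost} gives
\[
\|(1-\Pi)(|u|^2u)\|_A\le e^{-1/(4\sigma)}\qquad(0\le t\le T).
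\]
The linear flow preserves the norm of $A$. As long as $\|\phi-u\|_A\le1$, Duhamel's formula and Gronwall's inequality therefore yield
\[
\|\phi(t)-u(t)\|_A\le T\exp\Big(N^{C\beta}T-\frac1{4\sigma}\Big)\le e^{-1/(5\sigma)},
\]
where we used \eqref{small}. By continuity this holds on all of $[0,T]$.

Together with \eqref{lawy}, this shows that the Fourier coefficients of $\phi(T)$ and $V(T)$ on $Z\Lambda$ differ by at most $2\eta$ in $\ell^2$. As $N^{s+o(1)}\eta\to0$, \eqref{Vgrows} gives
\begin{equation}\label{instability}
\|\phi(0)-U_0\|_{H^s}\lesssim(\log N)^{-c_0/4},\qquad
\|\phi(T)\|_{H^s}\gtrsim(\log N)^{c_0/4}.
\end{equation}

Put $c=c_0/8$. For $j\ge2$ let $\mathcal O_j$ be the set of $\phi_0\in H^s$ whose solution satisfies $\|\phi(t)\|_{H^s}>j(\log t)^c$ for some $t>j$. This set is open, by continuity of the flow. Since $T=N^{2s+o(1)}$, \eqref{instability} shows that its closure contains every trigonometric polynomial. So $\mathcal O_j$ is dense, and the first limit in \eqref{growth} is infinite on the residual set $\bigcap_j\mathcal O_j$. The symmetry $\phi(t)\mapsto\overline{\phi(-t)}$ gives a residual set for the second limit, and we intersect the two.
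\end{proof}

\section{Proof of Proposition \ref{almost}}\label{s:proof}

We begin with the consequence of Proposition \ref{set}(iii) which excludes the fast resonances.

\begin{lemma}\label{nonres}
Consider a quadruple in $\B$ with $m_1,m_3\in\Lambda\cup\{0\}$. If
\[
(m_1-m_2)\cdot(m_3-m_2)\ne0,
\]
then $|\Omega|\ge N^2$. This is the case whenever $m_1=0$ and $m_2,m_4\ne0$.
\end{lemma}

\begin{proof}
Put $\alpha=m_1-m_2$ and $\alpha'=m_3-m_2$. By \eqref{Omega},
\[
\Omega=-2|Z|^2\,\alpha\cdot\alpha'+O\big(N\sigma^{-2}(|\alpha|+|\alpha'|)+\sigma^{-4}\big).
\]
If $|\alpha|\ge2|\alpha-\alpha'|$, then $\alpha\cdot\alpha'\ge|\alpha|^2/2$. Otherwise $|\alpha|+|\alpha'|\le N^{o(1)}$, while $|\alpha\cdot\alpha'|\ge1$. In both cases $|\alpha|+|\alpha'|\le N^{o(1)}|\alpha\cdot\alpha'|$, so the first term dominates.

If $m_1=0$, then $\alpha\cdot\alpha'=-m_2\cdot m_4$ and $m_2+m_4=m_3$. When $m_2,m_4\ne0$ this inner product is nonzero: directly if $m_3=0$, and by Proposition \ref{set}(iii) if $m_3\in\Lambda$.
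\end{proof}

We argue by continuity. Suppose that \eqref{lawy}, \eqref{lawh} and $\|U\|_{H^1}\le N^\beta$ hold on an interval $[0,t_*]\subset[0,T]$. It suffices to prove \eqref{lawE} on this interval and to improve these three bounds by a factor of two. All estimates below refer to $[0,t_*]$.

By \eqref{lawh}, the part of $u$ with $\omega>\log^2N$ has norm at most $N^{-100}$ in $A$. There are $O(\sigma^{-3}\log^8N)$ remaining frequencies. By Cauchy--Schwarz and \eqref{small},
\begin{equation}\label{wiener}
\|y\|_A\la\sigma^{-3/2}\eta\le\sigma,\qquad \|U\|_A+\|u\|_A\la1 .
\end{equation}

\subsection*{The energy of the low frequencies}
Expand $\Pi_0(|u|^2u)$ using $u=U+V+y$. Terms with exactly two factors $U$ have nonzero index and do not contribute. By Proposition \ref{set}(ii), the only terms with a factor $V$ and no factor $y$ add up to $2\|V\|^2U$. Thus
\[
\D U=\Pi_0(|U|^2U)+2\|V\|^2U+F,
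\]
where each term of $F$ has one factor $y$ and another factor $V$ or $y$. Since $F$ has frequencies of size at most $\sigma^{-2}$,
\[
\|F\|_{H^1}\la\sigma^{-2}\eps\eta\le\eps^2\sigma^{-3}N^{-1}.
\]
Put $H=-\Delta U+\Pi_0(|U|^2U)$. Then $\partial_tU=-i(H+2\|V\|^2U+F)$, and $\langle U,H\rangle$ is real. It follows that
\[
\Big|\frac d{dt}E(U)\Big|=|\Im\langle F,H\rangle|\le\|F\|_{H^1}\|H\|_{H^{-1}}\la\eps^2\sigma^{-3}N^{-1}.
\]
Since $\eps^2T=N^{o(1)}$, this and \eqref{small} prove \eqref{lawE}. We record that
\begin{equation}\label{Ubounds}
\|U\|_{H^1}\lesssim1,\qquad\|\D U\|_{H^1}+\|\D U\|_A\la1 .
\end{equation}

\subsection*{The distance to the cascade}
Let $U'$ be the part of $U$ with $|\xi|\le\sigma^{-1}\log^2N$, and put $G=U'+V$. Thus $\|U-U'\|_A\le N^{-100}$, and all frequencies of $|G|^2G$ lie in $\B$.

Consider the terms of $(\Pi-\Pi_0)(|G|^2G)$. Those with $\xi_2\in\{\xi_1,\xi_3\}$ contribute $(2\|G\|^2-|\hat V(\xi)|^2)\hat V(\xi)$ at the frequency $\xi$. Those in which $\xi_1,\xi_2,\xi_3\in Z\Lambda$ form a right angle at $\xi_2$ have $\xi_4\in Z\Lambda$, by Proposition \ref{set}(i). Comparing with \eqref{resonant} and \eqref{V}, we obtain
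\begin{equation}\label{Geq}
(\Pi-\Pi_0)(|G|^2G)=\D V+2(\|G\|^2-M)V+S,
\end{equation}
where $S$ is the sum of the remaining terms.

Up to exchanging the first and third factors, the indices $(m_1,m_2,m_3)$ of a term of $S$ have one of the forms
\[
(\lambda,\lambda',\lambda''),\quad(\lambda,0,\lambda'),\quad(\lambda,\lambda',0),\quad(0,\lambda,0),\quad(\lambda,0,0),
\]
with $\lambda,\lambda',\lambda''\in\Lambda$, and with $\lambda\ne\lambda'$ in the third form. For the first four forms, $(m_1-m_2)\cdot(m_3-m_2)\ne0$. This follows from the definition of $S$ for the first form, and from Proposition \ref{set}(ii),(iii) for the others. So $|\Omega|\ge N^2$ by Lemma \ref{nonres}.

For the last form, $\Omega=-2(Z\lambda-\xi_2)\cdot b$ with $b=\xi_3-\xi_2\ne0$. Here $|\xi_2||b|^2\lesssim\sigma^{-3}\log^6N=o(N^{1-\beta})$, so \eqref{D1} gives
\[
|\Omega|^{-1}\le N^{\beta-1}|b|\le N^{\beta-1}(|\xi_2|+|\xi_3|).
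\]

Let $y_1$ be obtained from $S$ by dividing each term by its value of $\Omega$. By \eqref{product}, \eqref{Vbounds} and \eqref{Ubounds},
\begin{equation}\label{corrector}
\|y_1\|+\|\D y_1-S\|\la\eps/N .
\end{equation}
Put $z=y-y_1$. This function lies in the range of $\Pi-\Pi_0$, and $\|z\|\le2\eta$. Conservation of mass gives
\[
\|G\|^2-M=-2\Re\langle y,V\rangle-\|y\|^2+O(N^{-100}).
\]
We also have $\|y\|_A\|y\|\la\sigma\eta\le\eps/N$. Subtracting \eqref{Geq} from the equation for $V+y$ and linearizing the cubic term at $G$, we find
\begin{equation}\label{zeq}
\D z=(\Pi-\Pi_0)\big(2|G|^2z+G^2\bar z\big)-4\Re\langle z,V\rangle V+F_1,
\qquad\|F_1\|\la\eps/N .
\end{equation}
In particular $\|\D z\|\la\eta$.

Now $\frac d{dt}\|z\|^2=2\Im\langle\D z,z\rangle$. The real potential $2|G|^2$ contributes nothing. The terms $V^2\bar z$ and $\Re\langle z,V\rangle V$ contribute $O(\|V\|_A^2\|z\|^2)$. Apart from $F_1$, this leaves
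\[
\big\langle((U')^2+2U'V)\bar z,z\big\rangle .
\]
Every quadruple in this expression has $m_1=0$, $m_3\in\Lambda\cup\{0\}$ and $m_2,m_4\ne0$. So $|\Omega|\ge N^2$ by Lemma \ref{nonres}. We integrate by parts in time, using the identity following \eqref{product} and the bound $\|G\|_A+\|\D G\|_A\la1$. The integral of this expression over $[0,t]$ is then $\la TN^{-2}\eta^2$ in modulus. Since $\|z(0)\|\la\eps/N=\eps\sigma^{1/2}\eta$, we conclude that
\[
\|z(t)\|^2\le N^{C\beta}\big(\eps\sigma^{1/2}T+TN^{-2}\big)\eta^2+C\int_0^t\|V\|_A^2\|z\|^2\,dt'.
\]
By \eqref{Vbounds}, Gronwall's inequality costs a factor $N^{o(1)}$. Hence \eqref{small} and \eqref{corrector} give $\|y\|\le\eta/2$.

\subsection*{The weighted mass}
Call a frequency in $\B$ \emph{outer} if $\omega\ge\frac13$, and \emph{inner} otherwise. The inner part of $u$ is $v=U_{\rm in}+V+y_{\rm in}$. We first need bounds on short time intervals.

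\begin{lemma}\label{local}
If $I\subset[0,t_*]$ and $|I|\le1$, then
\[
\|\langle\nabla\rangle U\|_{X(I)}+\|U\|_{X_A(I)}+\|v\|_{X(I)}\la1,\qquad
\|V\|_{X_A(I)}\la\eps,\qquad\|h\|_{X(I)}\la\sigma .
\]
\end{lemma}

\begin{proof}
All but the last bound follow from \eqref{duhamel}, \eqref{Vbounds}, \eqref{wiener} and \eqref{Ubounds}.

The function $\D h$ is the outer part of $\Pi(|u|^2u)$ with the weight $e^{\omega(\xi_4)}$, and this weight is at most $e^{\omega(\xi_1)+\omega(\xi_2)+\omega(\xi_3)}$. Terms with exactly one outer input have $L^2$ norm $\lesssim\|v\|_A^2\|h\|\la\sigma$. In a term with no outer input, some input has $\omega\ge\frac19$. The corresponding part of $v$ has norm $\lesssim\sigma\|\nabla U\|+\eta\lesssim\sigma$, so these terms obey the same bound. To terms with at least two outer inputs we apply Lemma \ref{multi}(a). By \eqref{duhamel},
\[
\|h\|_{X(I)}\la\sigma+\|h\|_{X(I)}^2+\|h\|_{X(I)}^3 .
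\]
Since $h$ is smooth, the left side is continuous in the right endpoint of $I$, and it is $\la\sigma$ when $I$ is short enough. A continuity argument completes the proof.
\end{proof}

Let $W(\xi)=(e^{\omega(\xi)}-e)_+^2$ and $\W(t)=\sum_\xi W(\xi)|\hat u(t,\xi)|^2$. Then $\W(0)=0$. Treating the ranges $\omega\ge2$ and $\frac13\le\omega<2$ separately, and using \eqref{Ubounds}, we have
\begin{equation}\label{hW}
\|h\|^2\lesssim\W+\sigma^2\|\nabla U\|^2+\eta^2\lesssim\W+\sigma^2 .
\end{equation}
We claim that on each interval $I$ as in Lemma \ref{local},
\begin{equation}\label{increment}
\Big|\int_I\frac{d\W}{dt}\,dt\Big|\le N^{C\beta}\eps\sigma^{5/2}+C\int_I\|V\|_A^2\|h\|^2\,dt .
\end{equation}
Granting this, we sum over at most $T+1$ intervals and use \eqref{small} and \eqref{hW} to get
\[
\W(t)\lesssim\sigma^2+\int_0^t\|V\|_A^2(\W+\sigma^2)\,dt'.
\]
By \eqref{Vbounds} and Gronwall's inequality, $\W\le N^{o(1)}\sigma^2$. Hence $\|h\|\le\frac12N^\beta\sigma$, which closes the continuity argument.

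It remains to prove \eqref{increment}. By \eqref{galerkin} and symmetrization,
\[
\frac{d\W}{dt}=-\frac12\Im\sum\Psi\,\hat u(\xi_1)\overline{\hat u(\xi_2)}\hat u(\xi_3)\overline{\hat u(\xi_4)},
\]
where the sum is over quadruples in $\B$ and
\[
\Psi=W(\xi_1)-W(\xi_2)+W(\xi_3)-W(\xi_4).
\]
If $\Psi\ne0$, then some frequency has $\omega>1$. By subadditivity, at least two frequencies are then outer. Subadditivity also gives
\[
|\Psi|\le2e^{\omega(\xi_1)+\dots+\omega(\xi_4)}.
\]
We write each outer factor as $e^{-\omega}\hat h$. The sum becomes a sum of quadrilinear forms in $h$ and $v$ with a bounded multiplier $\mu$. We distinguish four cases, recalling that $\sigma^3\le\eps\sigma^{5/2}$.

\medskip\noindent{\bf Case 1: at least three frequencies are outer.}
By Lemmas \ref{multi}(a) and \ref{local}, the contribution is $\la\sigma^3$.

\medskip
In the remaining cases there are exactly two inner factors. We expand each of them as $U_{\rm in}+V+y_{\rm in}$.

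\medskip\noindent{\bf Case 2: an inner factor is $y_{\rm in}$.}
At each time the contribution is $\lesssim\|y\|_A\|u\|_A\|h\|^2\la\sigma^3$, by \eqref{wiener}. From now on each inner factor is $U_{\rm in}$ or $V$.

\medskip\noindent{\bf Case 3: exactly one of the two outer factors is conjugated.}
By symmetry we may take the outer frequencies to be $\xi_1,\xi_2$. Then $\Psi=W(\xi_1)-W(\xi_2)$, and
\[
|\omega(\xi_1)-\omega(\xi_2)|\le\omega(\xi_3)+\omega(\xi_4)\le\tfrac23 .
\]
The mean value theorem gives $|\mu|\lesssim\omega(\xi_3)+\omega(\xi_4)$. On the frequencies of $U$ we have $\omega=\sigma|\xi|$, and on those of $V$ we have $\omega\la\sigma^{1/2}$. By Lemmas \ref{multi}(a) and \ref{local}, the contribution is $\la(\sigma+\eps\sigma^{1/2})\sigma^2$.

\medskip\noindent{\bf Case 4: both outer factors, or neither, are conjugated.}
By symmetry we may take the outer frequencies to be $\xi_2,\xi_4$.

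\smallskip\noindent{\bf Case 4(a): the inner factors are $V,V$.}
At each time the contribution is $\lesssim\|V\|_A^2\|h\|^2$. This is the last term of \eqref{increment}.

\smallskip\noindent{\bf Case 4(b): the inner factors are $U_{\rm in},U_{\rm in}$.}
We have $\frac13\le\omega(\xi_2)\le\sigma|\xi_2|$ and $|\xi_2|^2\le|\Omega|+|\xi_1|^2+|\xi_3|^2$. Therefore
\[
|\mu|\lesssim\sigma\langle\Omega\rangle^{1/2}+\sigma|\xi_1|+\sigma|\xi_3| .
\]
Split $\mu$ into three parts accordingly. To the first we apply Lemma \ref{multi}(b) with $U_{\rm in}$ in $X_A$. To the others we apply Lemma \ref{multi}(a), with a derivative on one factor $U_{\rm in}$. The contribution is $\la\sigma^3$.

\smallskip\noindent{\bf Case 4(c): the inner factors are $U_{\rm in},V$.}
We may assume that $\xi_1=p$ has index zero and that $\xi_3=Z\lambda$. If $m_2,m_4\ne0$, then $|\Omega|\ge N^2$ by Lemma \ref{nonres}. Otherwise we may assume that $m_2=0$. Then $b=\xi_2-p$ satisfies $0<|b|\le2\sigma^{-2}$, since $\xi_2$ is outer and $p$ is inner. By \eqref{Omega}, $\Omega=2(Z\lambda-p-b)\cdot b$, so \eqref{D2} applies. In either situation
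\[
|\mu|\lesssim\sigma^{1/2}\langle\Omega\rangle^{1/2}\langle p\rangle .
\]
We apply Lemma \ref{multi}(b) to $\langle\nabla\rangle U_{\rm in},h,V,h$, with $V$ in $X_A$. The contribution is $\la\eps\sigma^{5/2}$.

\medskip
This proves \eqref{increment}, and with it Proposition \ref{almost}. \qed

\section{Proof of Proposition \ref{set}}\label{s:set}

The arrangement of frequencies in generations, and the model configuration used below, are those of \cite{CKSTT10}. We use only squares, and we remove unwanted rectangles by a counting argument. A translation then gives properties (ii) and (iii).

\subsection*{Generations}
Consider the four pairwise nonproportional linear forms on $\C^2$,
\[
e_1(x)=x_1,\qquad e_2(x)=x_2,\qquad f_\pm(x)=\frac{x_1+x_2}2\pm i\,\frac{x_1-x_2}2 .
\]
Their values are the vertices of a square with diagonals $\{e_1,e_2\}$ and $\{f_+,f_-\}$. For $0\le j\le n$, let \emph{generation $j$} consist of the $2^n$ forms $\ell=g_1\otimes\dots\otimes g_n$ on $(\C^2)^{\otimes n}$ with
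\[
g_l\in\{f_+,f_-\}\quad(l\le j),\qquad g_l\in\{e_1,e_2\}\quad(l>j).
\]
A \emph{family} consists of two forms of generation $j-1$ and two of generation $j$ which agree outside the $j$th factor. Its values at any point are the vertices of a square, and each diagonal lies in one generation. A form of generation $j$ belongs to one family with generation $j-1$ if $j>0$, and to one with generation $j+1$ if $j<n$.

Let $\ell_1,\ell_2,\ell_3$ be distinct forms from these generations. Suppose that the real quadratic polynomial
\begin{equation}\label{rightangle}
(\ell_1(x)-\ell_2(x))\cdot(\ell_3(x)-\ell_2(x))
\end{equation}
vanishes identically. We claim that the three forms lie in one family. The nonzero forms $\ell_1-\ell_2$ and $\ell_3-\ell_2$ cannot be independent, and their ratio must be imaginary. Hence $(1-it)\ell_2=\ell_1-it\ell_3$ for some real $t\ne0$. If $\ell_1$ and $\ell_3$ differed in two or more factors, then separating one such factor from the rest would exhibit the right side as a matrix of rank two. The left side has rank one. So $\ell_1$ and $\ell_3$ differ in a single factor, and $\ell_2$ shares their other factors. In that single factor the three forms use three of $e_1,e_2,f_+,f_-$, so both kinds occur. This proves the claim.

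\subsection*{Choice of a point}
Let $x^0=(1,i)^{\otimes n}$. At $(1,i)$ the forms $e_1,e_2,f_+,f_-$ take the values $1,i,1+i,0$. So $|\ell(x^0)|=2^{j/2}$ for $2^{n-j}$ forms of generation $j$, and $\ell(x^0)=0$ for the others.

Let $P(x)$ be the product of all the nonzero polynomials \eqref{rightangle} and of $|\ell(x)-\ell'(x)|^2$ over all $\ell\ne\ell'$. It has degree at most $D=C^n$, for an absolute integer $C$. Let $Q$ be a positive multiple of $2^n$. A nonzero polynomial of degree at most $D$ cannot vanish on a grid with $D+1$ points in each direction. So there is a point
\[
x=Qx^0+2^nx'\qquad\text{with}\quad P(x)\ne0,
\]
where the real coordinates of $x'$ lie in $\{0,\dots,D\}$. The numbers $\ell(x)$ are distinct Gaussian integers, and three of them form a right angle only if they belong to one family. Also
\[
|\ell(x)-Q\ell(x^0)|+1\le B,
\]
where $B=4^{n+1}D$ does not depend on $Q$. We fix $Q\le C(s)^n$ so large that
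\begin{equation}\label{Qlarge}
2^n(B/Q)^{2s}\le\tfrac12 .
\end{equation}

\subsection*{The lattice}
Let $K\le C(s)^n$ be an integer bounding all $|\ell(x)|$. Put $\lambda_*=(1,K+2)$, and choose a prime $q$ with $2(K+2)^2<q\le4(K+2)^2$. Define
\[
\Gamma=\Z\lambda_*+q\Z^2,\qquad
\Lambda_j=\{\lambda_*+q\ell(x):\ \ell\text{ in generation }j\},\qquad
\Lambda=\bigcup_{j=0}^n\Lambda_j .
\]
Property (i) holds by the choice of $x$. Every element of $\Lambda$ is congruent to $\lambda_*$ modulo $q$, and $0<|\lambda_*|^2<q$. This gives (ii).

For (iii), suppose that $\lambda=m+m'\in\Lambda$, with $m,m'\in\Gamma$ and $m\cdot m'=0$. Modulo $q$ we have $m\equiv a\lambda_*$ and $m'\equiv(1-a)\lambda_*$ for some integer $a$. Thus $a(1-a)\equiv0$. After exchanging $m$ and $m'$ if necessary, we have $m=qk$ and $m'\equiv\lambda_*$. Orthogonality gives $|m|\le|\lambda|$, so $|k|\le K+1$. It also gives
\[
k_1+(K+2)k_2=k\cdot\lambda_*\equiv k\cdot m'=0\pmod q .
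\]
The left side has modulus less than $q$, so it vanishes. Since $|k_1|\le K+1$, this forces $k=0$. Property (iii) follows.

\subsection*{The solution}
Take the solution $b$ of Theorem \ref{toy}, and put $r_\lambda=b_j$ for $\lambda\in\Lambda_j$. The only rectangles in $\Lambda$ are the families, so \eqref{resonant} reduces to \eqref{toyeq}. The first two bounds in (iv) are immediate.

Since $2s\le1$, the function $t\mapsto t^{2s}$ is subadditive. By \eqref{Qlarge},
\[
\Big|(qQ)^{-2s}\sum_{\lambda\in\Lambda_j}|\lambda|^{2s}-2^{n-(1-s)j}\Big|\le\frac12 .
\]
Therefore, with absolute constants,
\[
|r(0)|_s^2\lesssim(qQ)^{2s}2^n\big(2^{-5n/6}+e^{-2\nu n}\big),\qquad
|r(\tau_0)|_s^2\gtrsim(qQ)^{2s}2^n .
\]
This gives the last bound in (iv), with $c_0=\min(\frac14,\frac\nu2)$, for all large $n$. \qed

\end{document}
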